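\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\HF}{\mathcal H_{a,b}}

\begin{document}

\title{The space of half-flat structures with prescribed periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 53C29, 53C10, 58D27 Secondary: 35J60, 57R15}
\keywords{half-flat structure, holonomy $G_2$, h-principle, Fr\'echet manifold, underdetermined elliptic system}
\maketitle

\noindent{\bf Abstract.}
We show that a closed spin $6$-manifold carries half-flat $SU(3)$-structures whose closed $3$-form and $4$-form lie in arbitrarily given cohomology classes. The unobstructed structures with given classes form a Fr\'echet manifold, weakly homotopy equivalent to the space of all $SU(3)$-structures. Every pair of classes is induced by an embedding of the $6$-manifold into a $7$-manifold with holonomy $G_2$.

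\section{Introduction}

N. Hitchin \cite{H} described metrics with holonomy in $G_2$ by an evolution equation on a $6$-manifold $M$. The initial data are the $SU(3)$-structures $(\omega,\rho+i\hat\rho)$ for which $\rho$ and $\sigma=\omega^2/2$ are closed. They are called half-flat \cite{CS}, and we call $[\rho]\in H^3(M,\R)$, $[\sigma]\in H^4(M,\R)$ their periods. Any oriented hypersurface of a $G_2$-manifold is half-flat, and every real analytic half-flat structure arises in this way \cite{B2,CLSS}. The purpose of this paper is to solve the global existence problem for such data. We determine which closed manifolds carry them and with which periods, and we classify the unobstructed ones up to deformation.

Half-flat structures have mostly been studied in the presence of symmetry, see for instance \cite{C,MS}. The corresponding problem for holonomy $Spin(7)$ was solved by Crowley and Nordstr\"om \cite{CN}, who proved an h-principle for coclosed $G_2$-structures. In dimension six there is an h-principle for $\rho$ alone, due to Donaldson \cite{D}, and one for $\sigma$ alone, due to Mayther \cite{M}. These theorems concern open conditions on closed forms. The two forms of a half-flat structure are tied by seven pointwise equations, so the theorems do not apply, and to our knowledge the coupled problem has remained open. For bare existence one can also use Smale--Hirsch theory to immerse $M$ in a known $G_2$-manifold, such as $\R^7$ or the space $\Lambda^2_-S^4$ of \cite{BS}. But the periods are then pulled back from the target (in these two cases $[\rho]=0$), and no classification results.

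Our result is the following.

\begin{thm}\label{main}
Let $M$ be a closed connected oriented spin $6$-manifold and let $a\in H^3(M,\R)$, $b\in H^4(M,\R)$. The unobstructed half-flat structures with periods $(a,b)$ form a non-empty Fr\'echet manifold, weakly homotopy equivalent to the space of all $SU(3)$-structures. Moreover, $M\times\R$ carries a torsion-free $G_2$-structure $\varphi$ with holonomy equal to $G_2$ such that $[\varphi]=a$ and $[*\varphi]=b$.
\end{thm}

Section 4 contains a fuller statement, which also controls the metric of $M$.

The method comes from Opozda's work \cite{O} on minimal affine Lagrangian submanifolds. She has an underdetermined equation whose linearization is $d$. Looking for the correction in the image of the codifferential, she gets a determined equation linearized by the Laplacian. She solves it in one H\"older space by the implicit mapping theorem and recovers smoothness by elliptic regularity. In our problem the linearization $L$ is $d$ followed by a bundle map, and the same scheme leads to the elliptic operator $LL^*$ (compare also \cite{FM}).

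As it stands, the scheme only deforms a given solution. To make it produce solutions we add rapidly oscillating exact forms whose amplitudes depend on the unknown. Their quadratic interaction replaces $LL^*$ by $h^2LL^*+1$, where $h$ is a small length, and the inverse of this operator has a universal bound. Hence any pair of closed forms within a universal $C^0$-distance of an $SU(3)$-structure can be corrected to a smooth half-flat structure. Such pairs are found in Section 3 by adapting the corrugations of Nash \cite{N} and Kuiper \cite{K}. The use of quadratic interactions of waves also goes back to \cite{N}; for the Einstein constraints it appears in \cite{CR,T}.

\section{Basic notions}

Let $V$ be an oriented $6$-dimensional real vector space. Set
$$E=\Lambda^3V^*\oplus\Lambda^4V^*,\qquad E'=\Lambda^2V^*\oplus\Lambda^3V^*,\qquad F=\R\oplus V^*.$$
For a positive coframe $e^1,\dots,e^6$ put $\kappa=e^5$, $\nu=e^6$ and
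$$\omega_1=e^{12}+e^{34},\qquad\omega_2=e^{13}-e^{24},\qquad\omega_3=e^{14}+e^{23},$$
$$\omega=\omega_1+\kappa\wedge\nu,\qquad\sigma=\omega^2/2,\qquad\rho+i\hat\rho=(\omega_2+i\omega_3)\wedge(\kappa+i\nu).$$
By an $SU(3)$-structure we mean a pair $u=(\rho,\sigma)\in E$ of this form, and we call the coframe adapted to $u$. The stabilizer of $u$ in $GL^+(V)$ is $SU(3)$. Thus $u$ determines $\omega$, $\hat\rho$ and the metric for which the coframe is orthonormal. Any unit covector occurs as $\nu$ in an adapted coframe, and $u,\nu$ determine $\kappa,\omega_1,\omega_2,\omega_3$.

We recall some facts from \cite{H}. The orbits of $\rho$ and of $\sigma$ are open. The volume forms $\vol(\rho)=\frac14\rho\wedge\hat\rho$ and $\vol(\sigma)=\frac16\omega^3$ depend only on $\rho$ and only on $\sigma$, respectively. Their squares are polynomials, of degrees $4$ and $3$, and their derivatives are
\begin{equation}\label{dvol}
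\dot\rho\mapsto\tfrac12\dot\rho\wedge\hat\rho,\qquad\dot\sigma\mapsto\tfrac12\dot\sigma\wedge\omega.
\end{equation}
Define a polynomial mapping $P=(P_0,P_1)$ on $E$ by
$$P_0(\rho,\sigma)=\vol(\rho)^2-\vol(\sigma)^2,\qquad P_1(\rho,\sigma)(X)=\iota_X\rho\wedge\sigma\quad(X\in V).$$
We trivialize $\Lambda^6V^*$ by the volume form of the structure $u$ under consideration, so that $P$ has values in $F$. We write $P'$ for the derivative of $P$ at $u$, and $Q$ for the quadratic term of its Taylor expansion there.

Let $\Lambda$ be the span of the $e^{ij}$ with $i,j\le4$. It has the bilinear form given by $p\wedge q=2\langle p,q\rangle e^{1234}$, which we extend complex bilinearly. For $z=p+iq$, where $p,q\in\Lambda$ are orthogonal to $\omega_2$, put
$$u[z]=(\omega_2\wedge\kappa-q\wedge\nu,\ e^{1234}+p\wedge\kappa\wedge\nu).$$
Then $u[z_0]=u$ for $z_0=\omega_1+i\omega_3$. The difference $u[z]-u$ lies in $\nu\wedge E'$ and is real linear in $z-z_0$. We claim that
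\begin{equation}\label{slice}
P(u[z])=-\bigl(\Re\langle z,z\rangle,\ \Im\langle z,z\rangle\,\nu\bigr).
\end{equation}
Both sides are polynomials, so we may take $z$ near $z_0$. Write $|p|^2=\langle p,p\rangle$. The components of $u[z]$ are the real part of the decomposable form $(\omega_2+iq/|q|)\wedge(\kappa+i|q|\nu)$ and half the square of $p/|p|+|p|\kappa\wedge\nu$. Their volumes are $|q|$ and $|p|$, which gives $P_0$. Direct substitution shows that $P_1$ vanishes on $e_1,\dots,e_5$ and equals $-2\langle p,q\rangle$ on $e_6$. This proves (\ref{slice}). In particular $P(u)=0$.

\begin{lemma}\label{algebra}
Let $u$ be an $SU(3)$-structure with metric $g$ and let $\nu$ be a unit covector.

\noindent{\rm (1)} The mapping $E'\ni\beta\mapsto P'(\nu\wedge\beta)\in F$ is surjective.

\noindent{\rm (2)} An adapted coframe with $e^6=\nu$ determines a real affine mapping $\mathsf w:\C\to\nu\wedge E'$ such that $P'\mathsf w(\zeta)=0$ and $Q(\mathsf w(\zeta))=(\Re\zeta,\Im\zeta\,\nu)$.

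\noindent{\rm (3)} For $\zeta\in\C\setminus\{0\}$ the pair $u[\zeta z_0]$ is an $SU(3)$-structure with metric $g+(|\zeta|^2-1)\nu^2$. It depends only on $u,\nu,\zeta$.
\end{lemma}

\begin{proof}
(1) By (\ref{slice}), varying $z$ in the directions $\C\omega_1$ yields all of $\R\oplus\R\nu$. The variation $(0,\omega_2\wedge\kappa\wedge\nu)$ changes $P_1(e_5)$ by $2$ and does not change $P_1(e_1),\dots,P_1(e_4)$. For $i,j\le4$ the variation $(e^i\wedge\kappa\wedge\nu,0)$ changes $P_1(e_j)$ by $\delta_{ij}$. The images of these variations span $F$.

(2) The forms $\tau_1=e^{12}-e^{34}$, $\tau_2=e^{13}+e^{24}$ are orthogonal to all $\omega_i$, and $\langle\tau_i,\tau_j\rangle=-\delta_{ij}$. Put
$$\tau=\tfrac12(\zeta+1)\tau_1+\tfrac i2(\zeta-1)\tau_2,\qquad\mathsf w(\zeta)=u[z_0+\tau]-u.$$
For real $s$ we have $\langle z_0+s\tau,z_0+s\tau\rangle=-s^2\zeta$, and (\ref{slice}) applies.

(3) Multiplication of $z_0$ by $\zeta/|\zeta|$ rotates the triple $\omega_1,\omega_2,\omega_3$ about $\omega_2$. Such a rotation is induced by an element of $SO(4)$ acting on $e^1,\dots,e^4$. Multiplication by $|\zeta|$ replaces $e^6$ by $|\zeta|e^6$.
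\end{proof}

\begin{lemma}\label{near}
There is a universal $\varepsilon_*>0$ with the following property. If $u$ is an $SU(3)$-structure, $|U-u|<\varepsilon_*$ and $P(U)=0$, then $U$ is an $SU(3)$-structure. It is joined to $u$ by a path of $SU(3)$-structures which depends smoothly on $(u,U)$ and is constant if $U=u$.
\end{lemma}

\begin{proof}
By Lemma \ref{algebra}(1), near $u$ the set $P^{-1}(0)$ is a manifold of dimension $35-7=28$. The orthogonal complement $\mathfrak m$ of $\mathfrak{su}(3)$ in $\mathfrak{gl}(V)$ also has dimension $28$. Hence $X\mapsto\exp(X)u$ is a diffeomorphism from a neighborhood of $0$ in $\mathfrak m$ onto a neighborhood of $u$ in $P^{-1}(0)$. Take the path $\exp(sX)u$. The radius is universal because all $SU(3)$-structures are equivalent.
\end{proof}

From now on $M$ is a closed connected oriented $6$-manifold, and $E,E',F$ denote the corresponding bundles. The space $\mathcal S$ of smooth $SU(3)$-structures on $M$ has the $C^\infty$ topology. It is non-empty exactly when $M$ is spin. An element $u$ is half-flat if $du=0$. For $u\in\mathcal S$ consider
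$$L=L_u=P'\circ d:C^\infty(E')\to C^\infty(F).$$
By Lemma \ref{algebra}(1) its symbol is surjective, so $LL^*$ is strongly elliptic. We call $u$ \emph{unobstructed} if $L$ is surjective. This is equivalent to $\ker L^*=0$, to the bijectivity of $LL^*$, and to the surjectivity of $L$ between H\"older spaces. The set of unobstructed half-flat structures with periods $(a,b)$ is denoted by $\HF$.

A family will be a continuous mapping from the closed unit ball $B\subset\R^k$, $k\ge0$, into a space of smooth sections with the $C^\infty$ topology. Only derivatives along $M$ will be taken, and the parameter $t\in B$ is often omitted. The H\"older exponent is always $1/4$. The next lemma is the form in which we use the regularity argument of \cite{O}.

\begin{lemma}\label{regularity}
Let $\Phi_t(\eta)=0$ be a second order system for a section $\eta$ of $F$, polynomial in $\eta$ and its derivatives, whose coefficients form a family. Let $\eta_0\in C^{2,1/4}$ be a solution for $t=t_0$ at which the linearization is strongly elliptic and is bijective from $C^{2,1/4}$ to $C^{0,1/4}$. For $t$ near $t_0$ there is a unique solution near $\eta_0$. It is smooth and depends continuously on $t$ in the $C^\infty$ topology. It is real analytic whenever the system is.
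\end{lemma}

\begin{proof}
Existence and uniqueness follow from the implicit mapping theorem. A $C^{2,1/4}$ solution of a smooth (analytic) system which is elliptic at that solution is smooth (analytic), see \cite[\S\S6.7, 6.8]{Mo}. The linearization at each of our solutions therefore has smooth coefficients, and by linear elliptic regularity it is bijective from $C^{m+2,1/4}$ to $C^{m,1/4}$ for all $m$. The implicit mapping theorem in these spaces, together with uniqueness, gives continuity in $C^{m+2,1/4}$.
\end{proof}

\section{Closed forms near $SU(3)$-structures}

In this section we enlarge the metric of an $SU(3)$-structure while changing its forms by almost exact ones. A fixed error becomes small when it is measured in a large metric.

\begin{lemma}\label{corrugation}
Let $u$ be a family of $SU(3)$-structures with metrics $g$. Let $\phi$ be a function without critical points on an open subset of $M$, and let $f$ be a family of functions supported in a compact part of this subset. For every $\delta>0$ there are a family $u'$ of $SU(3)$-structures with metrics $g+f^2d\phi^2$ and a family $\beta$ of sections of $E'$ such that
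$$|u'-u-d\beta|_g<\delta.$$
The families $u$ and $u'$ are homotopic. For those $t$ for which $f_t=0$, the homotopy is constant and $\beta_t=0$.
\end{lemma}

\begin{proof}
We use Kuiper's loop in the form given in \cite{CDS}. Let
$$J_0(x)=\frac1{2\pi}\int_0^{2\pi}e^{ix\cos\theta}\,d\theta$$
be the Bessel function and $j_0$ its first positive zero. The function $\operatorname{sgn}(x)(J_0(x)^{-2}-1)^{1/2}$ is a diffeomorphism from $(-j_0,j_0)$ onto $\R$. Denote its inverse by $x(s)$ and put
$$\zeta(s,\theta)=\sqrt{1+s^2}\;e^{ix(s)\cos\theta}.$$
The mean value of $\zeta$ in $\theta$ is $1$, and $\zeta(0,\theta)=1$.

Take $\nu=d\phi/|d\phi|$ and $s=f|d\phi|$. By Lemma \ref{algebra}(3), $u[\zeta(s,\theta)z_0]$ is an $SU(3)$-structure with metric $g+f^2d\phi^2$. Since $u[z]$ is affine in $z$, we can write
$$u[\zeta(s,\theta)z_0]=u+d\phi\wedge\partial_\theta\gamma(\cdot,\theta),$$
where $\gamma$ has values in $E'$, is $2\pi$-periodic in $\theta$ and vanishes where $f=0$. Set
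$$u'=u[\zeta(s,\lambda\phi)z_0],\qquad\beta=\lambda^{-1}\gamma(\cdot,\lambda\phi).$$
Then $u'-u-d\beta=-\lambda^{-1}(d\gamma)(\cdot,\lambda\phi)$, where $d\gamma$ is taken with $\theta$ fixed. This tends to $0$ uniformly as $\lambda\to\infty$. Multiplying $f$ by a constant running over $[0,1]$ gives the homotopy.
\end{proof}

\begin{thm}\label{approx}
Let $u_t$, $t\in B$, be a family of $SU(3)$-structures which are half-flat with periods $(a,b)$ for $|t|\ge1/4$. Let $\bar g$ be a metric on $M$ and $\delta>0$. For every sufficiently large $R$ there are a family $u'$ of $SU(3)$-structures and a family $v$ of closed sections of $E$ with periods $(a,b)$ such that

\noindent{\rm (1)} $|v-u'|<\delta$ in the metric of $u'$;

\noindent{\rm (2)} $u'_t=v_t=u_t$ for $|t|\ge1/2$, and $u'$ is homotopic to $u$ relative to these $t$;

\noindent{\rm (3)} the metric of $u'_t$ is $R^2\bar g$ for $|t|\le1/4$.
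\end{thm}

\begin{proof}
The closed sections with periods $(a,b)$ form an affine space. Hence there is a family $v^0$ of them with $v^0_t=u_t$ for $|t|\ge1/4$. Let $g_t$ be the metric of $u_t$. For large $R$ we have $R^2\bar g>g_t$ and $|u-v^0|_{R^2\bar g}<\delta/2$. As in \cite{N}, we write
$$R^2\bar g-g_t=\sum_jf_{j,t}^2\,d\phi_j^2$$
with finitely many pairs $f_j,\phi_j$ of the kind allowed in Lemma \ref{corrugation}. Indeed, near each point of $B\times M$ the left side is a combination, with positive coefficients, of the squares of $21$ constant covectors in a chart. These expressions are patched by functions whose squares sum to $1$.

Multiply all $f_{j,t}$ by a function of $t$ which equals $1$ for $|t|\le1/4$ and $0$ for $|t|\ge1/2$. Apply Lemma \ref{corrugation} to the resulting terms one after another, with errors whose sum is less than $\delta/2$. The metrics increase at each step, so the norms of forms do not increase. We obtain $u'$ and $\beta$ with $|u'-u-d\beta|<\delta/2$ in the metric of $u'$. Put $v=v^0+d\beta$. The difference $u-v^0$ vanishes for $|t|\ge1/4$, and for the other $t$ the metric of $u'_t$ is $R^2\bar g$. This gives (1), while (2) and (3) hold by construction.
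\end{proof}

\section{The space of half-flat structures}

We now state Theorem \ref{main} in full.

\begin{thm}\label{full}
Let $M$ be a closed connected oriented spin $6$-manifold and let $a\in H^3(M,\R)$, $b\in H^4(M,\R)$.

\noindent{\rm (i)} The set $\HF$ is a Fr\'echet manifold, and its inclusion into $\mathcal S$ is a weak homotopy equivalence.

\noindent{\rm (ii)} Let $u\in\mathcal S$, let $\bar g$ be a metric and let $\mu>0$. For every sufficiently large $R$ there is a real analytic $U\in\HF$, homotopic to $u$, whose metric lies between $(1-\mu)R^2\bar g$ and $(1+\mu)R^2\bar g$. It is induced on $M\times\{0\}$ by a torsion-free $G_2$-structure $\varphi$ on $M\times I$, where $I$ is an open interval, and the holonomy group of $\varphi$ is $G_2$.
\end{thm}

\noindent{\it Proof.} We begin with the neighborhood of a given $u\in\HF$, following \cite{O}. For a section $v$ of $E$ consider the equation
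\begin{equation}\label{local}
P(v+dL^*\eta)=0.
\end{equation}
Its linearization in $\eta$ at $(v,\eta)=(u,0)$ is the bijective operator $LL^*$. If $v$ is close to $u$ in $C^{0,1/4}$, there is a unique small solution $\eta(v)\in C^{2,1/4}$. The linearization at this solution is still strongly elliptic and bijective. By Lemma \ref{regularity} and its proof, $\eta(v)$ is smooth for smooth $v$, and near such $v$ the mapping $v\mapsto\eta(v)$ is smooth from $C^{m,1/4}$ to $C^{m+2,1/4}$ for every $m$. Put
$$\Pi_u(v)=v+dL^*\eta(v).$$
For smooth $v$ this is an $SU(3)$-structure, by Lemma \ref{near}. It is unobstructed, because the linearization of (\ref{local}) factors through its operator $L$. If $P(v)=0$, then $\Pi_u(v)=v$.

Let $Z$ be the Fr\'echet space of smooth exact sections of $E$, and let $Z_0=Z\cap\ker P'$. Then $Z=Z_0\oplus dL^*C^\infty(F)$, the projection onto the second summand being $dL^*(LL^*)^{-1}P'$. Near $u$ the set $\HF\subset u+Z$ is therefore the graph of a smooth mapping on an open subset of $Z_0$. All radii above can be chosen uniformly when $u$ ranges over a compact set. We have proved

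\begin{lemma}\label{retraction}
The set $\HF$ is a Fr\'echet submanifold of the affine space of closed sections of $E$ with periods $(a,b)$. If $u$ lies in a compact subset of $\HF$, and $v$ in this affine space is sufficiently close to $u$ in $C^{0,1/4}$, then $\Pi_u(v)\in\HF$. The structure $\Pi_u(v)$ is continuous in $(u,v)$, tends to $u$ in $C^{0,1/4}$ when $v$ does, and equals $v$ if $v$ is half-flat.
\end{lemma}

We turn to existence. Let $u$ be any family of $SU(3)$-structures. Using its metric and Levi-Civita connection, define for $h>0$
$$\|\eta\|_m=\sum_{i\le m}h^i\sup|\nabla^i\eta|+h^{m+1/4}[\nabla^m\eta]_{1/4}.$$
Here the H\"older seminorm is taken over pairs of points at distance at most $h$. For a fixed smooth tensor field $T$ we have $\|T\|_0\to\sup|T|$ as $h\to0$, uniformly in families. Put
$$A=h^2LL^*+1.$$
Any linear differential operator also acts on sections twisted by a flat bundle, namely componentwise in local parallel frames. We shall need this only when computing the holonomy.

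\begin{lemma}\label{inverse}
There is a universal constant $c_0$ such that, for a given family $u$ and all sufficiently small $h$, the operator $A:C^{2,1/4}\to C^{0,1/4}$ is bijective and $\|\eta\|_2\le c_0\|A\eta\|_0$. The same holds, for the same $h$, after twisting by any flat Euclidean bundle of rank at most $7$.
\end{lemma}

\begin{proof}
The operator is elliptic, self-adjoint and positive, hence bijective. Let $A_0=L_0L_0^*+1$, where $L_0$ belongs to the standard constant structure on $\R^6$. By Lemma \ref{algebra}(1), the full symbol of $A_0$ is bounded below by a positive multiple of $1+|\xi|^2$. Its inverse is a symbol of order $-2$, so it defines a bounded operator from $C^{0,1/4}(\R^6)$ to $C^{2,1/4}(\R^6)$, see \cite[Ch.~VI, \S5]{S}.

At $x\in M$ take normal coordinates built on an adapted coframe and dilate them by $1/h$. On the ball of radius $h^{-1/2}$ in the dilated coordinates, the coefficients of $A$ and $A_0$ differ by $O(h^{1/2})$ in $C^1$. Choose a cut-off function supported in this ball, equal to $1$ on the ball of half the radius, with derivatives $O(h^{1/2})$. Apply the estimate for $A_0$ to its product with $\eta$ and take the supremum over $x$. We get
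$$\|\eta\|_2\le\tfrac12c_0\|A\eta\|_0+O(h^{1/2})\|\eta\|_2$$
with a universal $c_0$, and the last term is absorbed for small $h$. A flat Euclidean bundle has parallel orthonormal frames on these balls, so the argument covers the twisted case.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{correction}
There are positive constants $\varepsilon_0,\delta_0,c$, depending only on $k=\dim B$, with the following property. Let $u$ be a family of $SU(3)$-structures and $e$ a family of sections of $E$ with $|e|\le\delta_0$. Then there is $h>0$ such that for every continuous function $\varepsilon:B\to(0,\varepsilon_0]$ one can find a family $\beta$ for which
$$U=u+\varepsilon^2e+d\beta$$
is a family of unobstructed $SU(3)$-structures with
$$|U-u|\le c\varepsilon<\varepsilon_*,\qquad\|U-u\|_0\le c\varepsilon^{1/2}.$$
\end{lemma}

\begin{proof}
Throughout the proof $c$ denotes constants depending only on $k$.

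We first choose the phases. Take a fine triangulation of $B\times M$. For $m=0,\dots,k+6$ let $O_m$ be the union of the open stars, in the barycentric subdivision, of the barycenters of the $m$-simplices. The sets $O_m$ cover $B\times M$, and each is a disjoint union of small open sets. Hence on $O_m$ there are functions $\phi_{m1},\dots,\phi_{m6}$ such that the Gram matrix of their differentials along $M$ has eigenvalues in $[0.9,1.1]$. For each $i$ there is also an adapted coframe on $O_m$ whose last element is $\nu_{mi}=d\phi_{mi}/|d\phi_{mi}|$. Let $\mathsf w_{mi}$ be the corresponding mapping from Lemma \ref{algebra}(2). Choose smooth functions $\chi_m$ with compact support in $O_m$ and $\sum\chi_m^2=1$.

Over $O_m$ write an element of $F$ as $\eta=(\eta_0,\sum_l\eta_{ml}\nu_{ml})$, and put
$$w_{ml}(\eta)=\sqrt2\,\chi_m\,\mathsf w_{ml}(\eta_0/6+i\eta_{ml}).$$
Number the pairs $(m,l)$ by $j=1,\dots,6(k+7)$ and set $\psi_j=3^j\phi_j$. Then
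\begin{equation}\label{waves}
w_j(\eta)=d\psi_j\wedge a_j(\eta),\qquad P'w_j(\eta)=0,\qquad\tfrac12\sum_jQ(w_j(\eta))=\eta.
\end{equation}
Here $a_j:F\to E'$ are affine bundle maps with coefficients bounded by $c$ and compactly supported in the domain of $\psi_j$.

Let $\psi_J$ run over the functions $2\psi_j$ and $\psi_l\pm\psi_j$, $j<l$. The factors $3^j$ ensure that $1\le|d\psi_J|\le c$ wherever $\psi_J$ is defined. Put
$$\theta_j=\frac{\psi_j}{\varepsilon^2h},\qquad\theta_J=\frac{\psi_J}{\varepsilon^2h},\qquad w(\eta)=\sum_jw_j(\eta)\cos\theta_j.$$
By (\ref{waves}) and the product formula for cosines,
\begin{equation}\label{square}
Q(w(\eta))=\eta+\sum_Jq_J(\eta)\cos\theta_J,
\end{equation}
where $q_J$ is a polynomial of degree at most $2$ in $\eta$, compactly supported in the domain of $\psi_J$. By Lemma \ref{algebra}(1) we can define $b_J(\eta)\in E'$ as the solution of least norm of
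\begin{equation}\label{corrector}
P'(d\psi_J\wedge b_J(\eta))=-q_J(\eta).
\end{equation}
The coefficients of the polynomials $b_J$ are smooth and bounded by $c$. Neither $a_j$ nor $b_J$ depends on $h$ or $\varepsilon$.

For a section $\eta$ of $F$ we now set
\begin{equation}\label{ansatz}
\beta(\eta)=\varepsilon^2h^2L^*\eta+\varepsilon^3h\sum_ja_j(\eta)\sin\theta_j+\varepsilon^4h\sum_Jb_J(\eta)\sin\theta_J
\end{equation}
and $U(\eta)=u+\varepsilon^2e+d\beta(\eta)$. Differentiation gives $U(\eta)=u+\varepsilon w+\varepsilon^2y$, where
\begin{align*}
y&=e+h^2dL^*\eta+\sum_Jd\psi_J\wedge b_J(\eta)\cos\theta_J+\varepsilon r,\\
r&=\sum_jh\,d(a_j(\eta))\sin\theta_j+\varepsilon\sum_Jh\,d(b_J(\eta))\sin\theta_J.
\end{align*}
Since $P$ is a polynomial with $P(u)=0$ and $P'w=0$, we have
$$P(U(\eta))=\varepsilon^2\bigl(P'y+Q(w)\bigr)+\varepsilon^3K(w,y,\varepsilon),$$
where $K$ is a universal polynomial in an adapted coframe. By (\ref{square}) and (\ref{corrector}) the oscillating terms of order $\varepsilon^2$ cancel. We are left with
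\begin{equation}\label{equation}
\Phi(\eta):=\varepsilon^{-2}P(U(\eta))=A\eta+P'e+\varepsilon G(\eta),\qquad G=P'r+K(w,y,\varepsilon).
\end{equation}

Let us estimate $G$. It is a sum of at most $c$ terms. Each term is a polynomial of degree at most $c$ in $\eta,h\nabla\eta,h^2\nabla^2\eta$, multiplied by the sine or cosine of $\sum n_j\theta_j$, with integers $|n_j|\le c$. Its coefficients are compactly supported where this phase is defined. They are polynomials in $\varepsilon$ and $h$, with tensor fields independent of $\varepsilon$ and $h$ as coefficients. Every derivative that falls on $u$ or on the coefficients of $a_j,b_J$ comes with a factor $h$, and the terms without such a factor are bounded by $c$. So we can fix $h$, independently of $\varepsilon\le1$, so small that all these coefficients have $\|\cdot\|_0\le c$, that $\|P'e\|_0\le c\delta_0$, and that Lemma \ref{inverse} holds.

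Since $h|d\theta_j|\le c\varepsilon^{-2}$, the trigonometric factors have $\|\cdot\|_0\le c\varepsilon^{-1/2}$. For $\|\eta\|_2\le1$ it follows that
\begin{equation}\label{small}
\|\varepsilon G(\eta)\|_0\le c\varepsilon^{1/2},\qquad\|\varepsilon DG(\eta)\dot\eta\|_0\le c\varepsilon^{1/2}\|\dot\eta\|_2.
\end{equation}
The second bound comes from the same bound on the coefficients of the differential operator $\varepsilon DG(\eta)$. It therefore persists after twisting as in Lemma \ref{inverse}. In the same way we get $|U(\eta)-u|\le c\varepsilon$ and $\|U(\eta)-u\|_0\le c\varepsilon^{1/2}$.

Choose $\delta_0$ and $\varepsilon_0$ small in terms of $c$, $c_0$ and $\varepsilon_*$. Then
$$\eta\mapsto-A^{-1}\bigl(P'e+\varepsilon G(\eta)\bigr)$$
maps the ball $\|\eta\|_2\le1$ into the ball of radius $1/2$ and has Lipschitz constant at most $1/2$. Its unique fixed point solves $\Phi(\eta)=0$. The linearization $D\Phi=A+\varepsilon DG$ is strongly elliptic and bijective, also after twisting. By Lemma \ref{regularity} the solution is smooth and forms a family. By Lemma \ref{near}, $U=U(\eta)$ is an $SU(3)$-structure. Finally, up to the trivialization of $\Lambda^6$,
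\begin{equation}\label{factor}
D\Phi=\varepsilon^{-2}L_U\circ D\beta,
\end{equation}
so $L_U$ is surjective.
\end{proof}

We can now prove (i). It suffices to deform any family $u:B\to\mathcal S$ with $u(\partial B)\subset\HF$ into $\HF$, relative to $\partial B$. After a radial reparametrization we may assume that $u_t\in\HF$ for $|t|\ge1/4$. Fix $\varepsilon_1\in(0,\varepsilon_0]$ and let $u',v$ be given by Theorem \ref{approx} with $\delta=\delta_0\varepsilon_1^2$. Apply Lemma \ref{correction} to $u'$ and $e=\varepsilon_1^{-2}(v-u')$. We take the function $\varepsilon$ equal to $\varepsilon_1$ for $|t|\le1/2$ and to a constant $\varepsilon_2$ for $|t|\ge3/4$. Since $e_t=0$ for $|t|\ge1/2$, we have $u'+\varepsilon^2e=v$. Thus $U=v+d\beta$ is a family in $\HF$.

The number $h$ does not depend on $\varepsilon_2$. Hence for $|t|\ge3/4$ the structures $U_t$ tend to $u_t$ in $C^{0,1/4}$ as $\varepsilon_2\to0$. For small $\varepsilon_2$ we may use Lemma \ref{retraction} to replace them by
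$$\Pi_{u_t}\bigl((1-s)U_t+su_t\bigr),\qquad s=4|t|-3.$$
The new family lies in $\HF$, agrees with $u$ on $\partial B$ and is everywhere within $\varepsilon_*$ of $u'$. By Lemma \ref{near} it is homotopic to $u'$, and hence to $u$, relative to $\partial B$. This proves (i).

For (ii) we use the same construction with $k=0$. The metric of $u'$ is $R^2\bar g$ and $|U-u'|\le c\varepsilon_1$. So the required bound on the metric holds if $\varepsilon_1$ is small in terms of $\mu$.

Fix a real analytic structure on $M$. Analytic tensor fields are dense among smooth ones \cite{G}. Write $v$ as the sum of an exact section and a section which is harmonic for an analytic metric. This shows that $v$ can be approximated by analytic closed sections with the same periods. Approximate also the coefficients of the polynomial differential operator $\eta\mapsto\beta(\eta)$ by analytic ones. The equation $P(v+d\beta(\eta))=0$ then becomes an analytic system, arbitrarily close to the one we have solved. By Lemma \ref{regularity} it has an analytic solution close to the old one. We may therefore assume that $U$ is analytic. The coefficients of $D\Phi$ have changed arbitrarily little in $C^{0,1/4}$. By Lemma \ref{inverse}, (\ref{small}) and (\ref{factor}), the operator $L_U$ is still surjective, and remains so after twisting by any flat Euclidean bundle of rank at most $7$.

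Write $U=(\rho,\sigma)$. An analytic half-flat structure on a closed manifold $M$ extends to a torsion-free $G_2$-structure $\varphi$ on some $M\times I$, see \cite{H,B2,CLSS}. If $s$ is the coordinate on $I$, then along $M\times\{0\}$
$$\varphi=\rho+\omega\wedge ds,\qquad*\varphi=\sigma+\hat\rho\wedge ds.$$
In particular $[\varphi]=a$ and $[*\varphi]=b$. The holonomy group is $G_2$ provided the universal cover has no non-zero parallel vector field \cite{B1}. The parallel fields on the cover define a flat Euclidean bundle $\mathcal V$ over $M$ of rank at most $7$, and we have to show that $\mathcal V=0$.

Let $Y$ be a parallel section of $\mathcal V$ over a ball in $M$. It is a local parallel vector field on $M\times I$, and along $M$ we write $Y=X+f\partial_s$. The forms $\iota_Y\varphi$ and $\iota_Y{*\varphi}$ are parallel. Hence their restrictions $\iota_X\rho+f\omega$ and $\iota_X\sigma-f\hat\rho$ are closed. By (\ref{dvol}) and the identity $\iota_X\dot\rho\wedge\sigma=\dot\rho\wedge\iota_X\sigma$, the derivative of $P$ at $U$ satisfies
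$$\bigl\langle P'(\dot\rho,\dot\sigma),(-f,X)\bigr\rangle\vol=\dot\rho\wedge(\iota_X\sigma-f\hat\rho)+\dot\sigma\wedge(\iota_X\rho+f\omega).$$
Stokes' theorem gives $\int\langle L_U\gamma,(-f,X)\rangle\vol=0$ for all sections $\gamma$ of $E'$ supported in the ball. The assignment $Y\mapsto(-f,X)$ is a global section of $(F\otimes\mathcal V)^*$. By a partition of unity, it annihilates the image of $L_U$ twisted by $\mathcal V$. This operator is surjective, so the section vanishes and $\mathcal V=0$. Theorem \ref{full} is proved, and Theorem \ref{main} follows on identifying $I$ with $\R$. \qed

\begin{remark}
{\rm An $SU(3)$-structure with a given metric amounts to a spin structure together with a unit spinor, up to sign. The real spinor bundle has rank $8$, so over a $6$-manifold all its unit sections are homotopic. Consequently two unobstructed half-flat structures with the same periods can be joined by a path of such structures exactly when they induce the same spin structure.}
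\end{remark}

\begin{example}
{\rm Let $M$ be the $6$-torus, so that $H^3\oplus H^4$ is the space of constant sections of $E$. The periods of translation invariant half-flat structures satisfy the seven equations $P(a,b)=0$. None of these relations survives without the symmetry. For each point $(a,b)$ of this $35$-dimensional space, $\HF$ has exactly $64$ components, one for each spin structure.}
\end{example}

\begin{remark}
{\rm Take $a=b=0$ in Theorem \ref{full}(ii) and replace $(\rho,\sigma)$ by $(R^{-3}\rho,R^{-4}\sigma)$. It follows that every Riemannian metric on a closed spin $6$-manifold is a uniform limit of metrics induced on it as a hypersurface in manifolds with holonomy $G_2$. The ambient metrics constructed here are defined on thin collars and are not complete.}
\end{remark}

\end{document}
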